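\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2cm]{geometry}
\usepackage{enumerate}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\cost}{cost}
\newcommand{\Sph}{\mathbb S^3}

\title{\scshape Embeddability in 3-Space is NP-complete}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that deciding whether a finite $2$-complex embeds in $3$-space is NP-complete. The problem was known to be decidable and NP-hard, but no elementary bound on its complexity was known. We obtain a polynomial certificate by attaching meridian discs to a thickening of the complex one at a time, and by showing that each disc adds little hyperbolic volume.
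\end{abstract}

\section{Introduction}

How hard is it to decide whether a finite $2$-complex embeds in $\mathbb R^3$? This is the three-dimensional analogue of planarity testing, and it contains Sphere Recognition as a special case.

\vspace{.3cm}

That special case has a long history. Rubinstein and Thompson \cite{Tho94} showed that it is decidable, and Ivanov \cite{Iva08} and Schleimer \cite{Sch11} placed it in NP. Zentner \cite{Zen18} placed it in co-NP under the generalised Riemann Hypothesis; Baldwin and Sivek \cite{BS26} have explained how recent work on the quasi-Riemann hypothesis removes that assumption. Carmesin and Lichev \cite{CL20} study the equivalent embedding problem for $2$-complexes with trivial rational first homology. They construct complexes on which every induction by edge contraction fails.

\vspace{.3cm}

Far less was known for arbitrary complexes. Matou\v sek, Sedgwick, Tancer and Wagner \cite{MSTW18} proved that embeddability is decidable, with a time bound larger than a tower of exponentials. De Mesmay, Rieck, Sedgwick and Tancer \cite{dMRST20} proved that it is NP-hard. The algorithm of \cite{MSTW18} enlarges the complex instead of contracting it. It passes to a thickening $M$ and proceeds as follows.
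\begin{enumerate}
\item If $M$ embeds, then in some embedding a short curve on $\partial M$ is a \emph{meridian}: it is essential and bounds a disc outside $M$.
\item Attach a $2$-handle along this curve, which simplifies $\partial M$, and repeat.
\end{enumerate}
Every repetition blows up the triangulation. We show that this can be avoided, and so close the gap between the two bounds.

\begin{theorem}\label{main}
The following problems are NP-complete.
\begin{enumerate}[(1)]
\item Given a finite simplicial complex of dimension $2$, or of dimension $3$, does it embed in $\mathbb R^3$?
\item Given a triangulated compact $3$-manifold, does it embed in $\Sph$?
\end{enumerate}
\end{theorem}

In particular, inputs of size $n$ can be decided in time $2^{\poly(n)}$.

We measure $M$ by its hyperbolic volume, and after every step we rebuild the triangulation from the geometry. The main point is that some meridian increases the volume by an amount depending only on the genus of $\partial M$. The growth is then additive. When $M$ has no essential annuli, meridians that are short in terms of the genus were found by Lackenby \cite{Lac02}. The difficulty comes from $I$-bundles in $M$, whose two sides must be simplified by the same homeomorphism. For this we need an embedded planar surface. As in \cite{MSTW18}, it comes from a theorem of Li \cite{Li10}, and we average over its boundary curves. Our new ingredient here is a normal form for it, and a length estimate, in the Delaunay decomposition of $M$.

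In Section \ref{sec2} we state two theorems and two lemmas, deduce Theorem \ref{main} from them, and collect the tools we cite. Sections \ref{sec3} and \ref{sec4} reduce the problem to manifolds bounded by tori, and Sections \ref{sec5} and \ref{sec6} treat those. Section \ref{sec7} contains some questions.

\section{Precise statement of the results}\label{sec2}

Manifolds are compact, connected, orientable and piecewise linear unless stated otherwise. Outside Section \ref{sec6}, boundary spheres are capped with balls as soon as they appear. A $3$-manifold \emph{embeds} if it embeds in $\Sph$. By Fox's theorem \cite{Fox48}, it then has an embedding whose complement is a union of handlebodies. We write $\poly(n)$ for a quantity bounded by a universal polynomial, and $c,C$ for positive universal constants, which may change from line to line.

Let $\partial_+M$ be the union of the components of $\partial M$ of genus at least two, and let $g(M)=-\chi(\partial_+M)$.

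\begin{definition}
A \emph{pair} $(M,\mu)$ is a $3$-manifold with a pants decomposition $\mu$ of $\partial_+M$. It has \emph{size} $n$ if it has a triangulation with at most $n$ tetrahedra and with $\mu$ in the $1$-skeleton. There are two kinds of \emph{moves}.
\begin{itemize}
\item An \emph{elementary move} replaces one curve of $\mu$ as in the pants graph.
\item A \emph{surgery} attaches a $2$-handle along a curve of $\mu$. Curves that become inessential or redundant, or that now lie on tori, are discarded.
\end{itemize}
We let $\cost(M,\mu)$ be the least number of moves leading to a manifold that embeds and has $\partial_+=\emptyset$.
\end{definition}

\begin{theorem}\label{thmA}
If $M$ embeds and $(M,\mu)$ has size $n$, then $\cost(M,\mu)\le\poly(n)$.
\end{theorem}

We regard each move as attaching a collar or a handle. An elementary move can involve an arbitrary amount of twisting, so we triangulate the result only after drilling.

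\begin{lemma}\label{realise}
Let $(M',\mu')$ arise by $d$ moves from a pair $(M,\mu)$ of size $n$. For every elementary move, drill out of its collar a copy of the curve that it removes, and call the result $Z$. Then the triangulation of $M$ extends to one of $(Z,\mu')$ of size $\poly(n)+O(d)$.
\end{lemma}

\begin{proof}
After attaching a collar with $\poly(n)$ tetrahedra, every pair of pants carries one fixed triangulation. Suppose a move replaces $\gamma$ by $\gamma'$. Then $\gamma'$ is the image of one of at most two standard curves under a power of the Dehn twist in $\gamma$. That power is realised by Dehn surgery on the copy of $\gamma$, so the drilled collar does not depend on it. Hence $O(1)$ tetrahedra perform the move and restore the fixed triangulation of the pants. The same is true of a surgery.
\end{proof}

Let $\partial M$ consist of tori. A \emph{marked triangulation of size $n$} has at most $n$ tetrahedra and, on each torus, a basis of homology given by edge paths of length at most $n$. The \emph{height} of a slope or a matrix is the largest absolute value of an entry.

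\begin{theorem}\label{thmB}
If $M$ embeds and has a marked triangulation of size $n$, then $M$ has a Dehn filling to $\Sph$ along slopes of height at most $2^{\poly(n)}$.
\end{theorem}

\begin{lemma}\label{lemC}
For triangulated $3$-manifolds bounded by spheres and tori, embeddability is in NP.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main} assuming Theorem \ref{thmA} and Lemma \ref{lemC}.]
Hardness is proved in \cite{dMRST20}. Let $M$ have $t$ tetrahedra and suppose that it embeds. After adding a collar it carries a pair of size $\poly(t)$. Theorem \ref{thmA} and Lemma \ref{realise} extend its triangulation to a manifold $Z$ of size $\poly(t)$ that embeds and is bounded by tori. The certificate is $Z$ together with the certificate of Lemma \ref{lemC} for $Z$. This proves (2).

Now let a connected complex $K$ embed in $\mathbb R^3$. A regular neighbourhood of $K$ has one handle for each simplex, and each handle meets $K$ in the cone over a subcomplex of its boundary sphere. Triangulate these spheres compatibly and cone them off. This gives a manifold $M$ of polynomial size, with non-empty boundary, that contains the second barycentric subdivision of $K$. The certificate is $M$ together with a certificate that $M$ embeds.
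\end{proof}

\textbf{Topological tools.} We use the following known results.

\begin{enumerate}[(T1)]
\item If a multicurve $\alpha$ meets $\mu$ in at most $I$ points, then $\poly(g)\log(I+2)$ elementary moves turn $\mu$ into a pants decomposition containing $\alpha$. This is proved for two pants decompositions in \cite{LY24}, and $\alpha$ extends to one meeting $\mu$ in $\poly(g)(I+1)$ points.
\item Let $M$ be irreducible with $n$ tetrahedra. Some normal system of discs of weight $2^{\poly(n)}$ cuts $M$ into $\partial$-irreducible pieces \cite[Section 6]{JT95}, \cite{HLP99}. If $M$ is $\partial$-irreducible, its JSJ system of annuli and tori is isotopic to a normal surface of weight $2^{\poly(n)}$ \cite[Propositions 2.4 and 2.5]{Mij05}.
\item \emph{Crushing} a normal sphere or disc deletes the tetrahedra that contain its quadrilaterals and pairs the remaining faces accordingly. It changes the manifold by undoing connected sums, cutting along discs, capping boundary spheres, and deleting components $B^3$, $\Sph$, $\mathbb{RP}^3$, $L(3,1)$ or $\mathbb S^2\times\mathbb S^1$ \cite{JR03,Bur14}. A sphere misses $\partial M$, so crushing it leaves the triangulation of $\partial M$ alone. Thus a manifold that embeds is a connected sum of irreducible ones, with the same boundary triangulation and no more tetrahedra in total.
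\item Let $X\subset\Sph$ be irreducible and $\partial$-irreducible, with complement a non-empty union of handlebodies. Then $X$ contains a connected planar surface $P$ with essential boundary curves, of one of two types \cite[Theorem 3]{Li10}. Either $P$ is essential and all but at most one of its boundary curves are meridians. Or all of them are meridians and $P$ is strongly irreducible and $\partial$-strongly irreducible. The last condition means that $P$ has a compressing or $\partial$-compressing disc on each side, and any two such discs on opposite sides meet.
\end{enumerate}

Li allows a third type: non-separating and incompressible, with at most one non-meridian. It reduces to the first. Among incompressible planar surfaces with at most one non-meridian that are not $\partial$-parallel, take one with the fewest boundary curves. A $\partial$-compression with connected result contradicts this choice. Otherwise there are two parts, one of which has at most one non-meridian. That part must be $\partial$-parallel, so its new boundary curve is a meridian, and then the other part contradicts the choice.

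\begin{lemma}\label{cut}
Let $F$ be a two-sided normal surface of weight $w$ in a manifold $M$ with $n$ tetrahedra, consisting of $\poly(n)$ discs, annuli and tori. Then $M$ cut along $F$ has a triangulation of size $\poly(n)$ in which the copies of $F$ are subcomplexes. Each of its boundary edges crosses at most $\poly(n)(w+1)$ of the original cells of $F$ and $\partial M$.
\end{lemma}

\begin{proof}
In each tetrahedron, all but at most six pieces lie between parallel normal discs. These slabs form an $I$-bundle, the parallelity bundle of \cite{Lac21}, attached to the other pieces along $O(n)$ rectangles. Its horizontal boundary is the complement of $O(n)$ discs in two copies of $F$. So its base can be triangulated with $\poly(n)$ triangles, with the rectangles lying over boundary edges. Choosing the edges from a spanning tree of the old cells, each crosses each old cell at most $\poly(n)$ times. Now subdivide the prisms and the other pieces.
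\end{proof}

\begin{observation}\label{knot}
Let a torus bound a region $W\subset\Sph$ that is not a solid torus. For infinitely many slopes, replacing $W$ by a solid torus with that meridian gives $\Sph$ again.
\end{observation}

\begin{proof}
The other side is a solid torus. Take any slope meeting its meridian once.
\end{proof}

\textbf{Geometric tools.} Fix a small Margulis constant $\varepsilon$. For a finite-volume hyperbolic manifold $N$ and a link $\Sigma$ of short geodesics, let $N[\Sigma]$ be $N$ without its $\varepsilon$-cusps and the $\varepsilon$-tubes about $\Sigma$. The \emph{normalised length} of a slope is its length when the cusp torus is scaled to area one. A tuple of slopes has total normalised length $L$ given by $L^{-2}=\sum L_i^{-2}$. There are universal constants $L_0$ and $\ell_0$ with the following properties \cite{HK08,BB04,FPS22}.

\begin{enumerate}[(G1)]
\item Filling cusps of $N$ along slopes with $L\ge L_0$ gives a hyperbolic manifold. The cores are geodesics of total length at most $C/L^2$, and the volume drops by at least $c/L^2$. The volume estimate also holds for multiples of slopes, which give orbifolds.
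\item If $\Sigma$ has total length $\ell\le\ell_0$, then $N-\Sigma$ is hyperbolic of volume at most $\vol N+C\ell$. The natural map $N[\Sigma]\to(N-\Sigma)[\emptyset]$ can be taken to be $C$-bilipschitz.
\end{enumerate}

We write $\|N\|$ for simplicial volume and $v_3$ for the volume of the regular ideal tetrahedron. Simplicial volume does not increase under Dehn filling. It is subadditive under gluing along tori, and additive along spheres and incompressible tori \cite{Som81}.

Fix $V_0\ge1$. The boundaries of the $\varepsilon$-thin components of $N$ have disjoint collars of definite width. So their number and their total area are at most $C\vol N$. Hence we can choose $L_1=O(\sqrt{V_0})$ with two properties whenever $\vol N\le3V_0$. First, (G1) applies to any slopes of normalised length at least $L_1$, and (G2) applies to their cores. Second, the two sides of a rectangular cusp have normalised length at most $L_1$.

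\begin{lemma}\label{drop}
There is $\eta=c/V_0$ such that $v_3\|N(s)\|\le\vol N-2\eta$ whenever $s$ is a slope of normalised length at most $L_1$.
\end{lemma}

\begin{proof}
Some multiple of $s$ has normalised length in $[L_0,L_0+L_1]$. By (G1) the orbifold filling has volume at most $\vol N-c/V_0$. A manifold cover of it of degree $d$ maps to $N(s)$ with degree $d$.
\end{proof}

The next lemma is a form of the J\o rgensen--Thurston theorem.

\begin{lemma}\label{kernel}
Let $G$ be hyperbolic of volume at most $V_0$, with geodesic boundary, possibly empty or non-compact. There is a geodesic link $\Sigma$ in its interior such that $G^\circ=G-\Sigma$ is hyperbolic with geodesic boundary, (G2) applies (to the doubles, if $\partial G\ne\emptyset$), and:
\begin{enumerate}[(a)]
\item $\vol G^\circ\le(1+\eta/2V_0)\vol G$;
\item $G^\circ[\emptyset]$ has a triangulation of size $\poly(V_0)$ in which every boundary curve of length $\lambda$ is homotopic to an edge path of length $\poly(V_0)(\lambda+1)$.
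\end{enumerate}
\end{lemma}

\begin{proof}
Work in the double. Let $\Sigma$ consist of the closed geodesics shorter than $\delta=c\eta/V_0$. Suppose the tube about a geodesic of length $\ell$ meets $\partial G$. Then it is invariant under the reflection, so the holonomy of its core has no rotation. Its boundary thus has area at least $c/\ell$, which gives $\ell\ge c/V_0>\delta$. So $\Sigma$ misses $\partial G$.

There are at most $C\vol G$ components, and (G2) gives (a). By Mostow rigidity the reflection of the drilled double is an isometry, so $\partial G^\circ$ is geodesic. By (G2), $G^\circ[\emptyset]$ has injectivity radius at least $c\delta$, and its boundary has bounded curvature. The usual triangulation from a net at that scale (compare \cite{KR11}) has $O(V_0/\delta^3)$ simplices and satisfies (b).
\end{proof}

\section{Proof of Theorem \ref{thmA}}\label{sec3}

Let $DY$ be the double of $Y$ along $\partial_+Y$, and put $V(Y)=\frac12v_3\|DY\|$. This is the total volume of the hyperbolic pieces left by cutting $Y$ along spheres, discs, and the JSJ annuli and tori. It is at most $v_3n$ if $Y$ has $n$ tetrahedra. Throughout, $g_0\le V_0$ are upper bounds for $g$ and $V$, to be chosen at the end.

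Given an embedding $Y\subset\Sph$, let $\hat Y$ be the union of $Y$ with the complementary regions bounded by tori. Define
\[
f(Y,\mu)=\sup\cost(\hat Y,\mu),
\]
the supremum being over all embeddings. If $Y$ embeds, then $\cost(Y,\mu)\le f(Y,\mu)$. We shall bound $f$. Manifolds with $\partial_+=\emptyset$ have $f=0$ and are discarded.

\begin{lemma}\label{split}
\begin{enumerate}[(a)]
\item If the $Y_j$ are connected summands of $Y$, or the pieces left by cutting along disjoint tori, then $f(Y,\mu)\le\sum f(Y_j,\mu)$.
\item If a curve of $\mu$ bounds a disc in $Y$, and the $Y_j$ result from cutting along it, then $f(Y,\mu)\le\poly(g_0)+\sum f(Y_j,\mu_j)$ for the induced decompositions $\mu_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
A connected sum embeds if and only if its summands do. For tori, treat the pieces in turn. Embed $\hat Y$ and form $\hat Y_1$, which contains $\hat Y$. Perform the moves for $\hat Y_1$, embed the result, and form $\hat Y_2$ in this new embedding. Continue in this way.

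In (b), surgery on the boundary of a separating disc produces a connected sum. If the disc does not separate, choose a curve that crosses its boundary once and every curve of $\mu$ at most once. The boundary of a neighbourhood of these two curves bounds a separating disc that cuts off a solid torus. Use that disc instead. All intersection numbers involved are $\poly(g_0)$, so (T1) bounds the extra moves.
\end{proof}

Call a pair \emph{reduced} if its manifold is irreducible and $\partial$-irreducible.

\begin{lemma}\label{reduce}
If $(Y,\mu)$ embeds and has size $n$, there are reduced pairs $(Y_j,\mu_j)$ of size $\poly(n)$ with $f(Y,\mu)\le\poly(n)+\sum f(Y_j,\mu_j)$. The sums of $V$ and of $g$ do not increase, and that of $g$ drops if $\partial_+Y$ is compressible.
\end{lemma}

\begin{proof}
Split into irreducible summands by (T3). Cut along the discs of (T2), and triangulate by Lemma \ref{cut}. Choose pants decompositions $\mu_j$ of length $\poly(n)$ that avoid the copies of the discs. Together with the boundaries of the discs they meet $\mu$ in $2^{\poly(n)}$ points. Apply (T1) and Lemma \ref{split}.
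\end{proof}

\begin{definition}
A pair $(Y,\mu)$ is \emph{standard} if $Y$ is glued along annuli, called \emph{hinges}, from pieces of three kinds.
\begin{itemize}
\item \emph{Guts} are finite-volume hyperbolic manifolds with non-empty geodesic boundary, truncated at their cusps. The hinges are the annular cusps.
\item \emph{Pages} are products of a pair of pants with an interval. The hinges are the three vertical annuli.
\item \emph{Bindings} are copies of $T^2\times I$, with $b\ge1$ parallel essential hinges on $T^2\times\{0\}$.
\end{itemize}
Every hinge has a binding on exactly one side. The curves of $\mu$ are the cores of the annuli in which the bindings meet $\partial_+Y$, together with geodesics of length at most $Cg_0$ on the boundary of the guts.
\end{definition}

\begin{lemma}\label{standard}
If $(Y,\mu)$ is reduced of size $n$, there are standard pairs $(Y_j,\mu_j)$ of size $\poly(V_0)$ with $f(Y,\mu)\le\poly(n)+\sum f(Y_j,\mu_j)$. Their guts are triangulated as in Lemma \ref{kernel}. Moreover $\sum g(Y_j)=g(Y)$ and $\sum V(Y_j)\le V(Y)+\eta/2$.
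\end{lemma}

\begin{proof}
Cut along the JSJ system, using (T2) and Lemma \ref{cut}. A piece meeting $\partial_+Y$ is hyperbolic with geodesic boundary, or an $I$-bundle over a surface of negative Euler characteristic, or Seifert fibred. In pieces of the first two kinds choose pants decompositions of length $\poly(n)$ of their part of $\partial_+Y$. With the boundaries of the annuli these form a pants decomposition $\mu^1$ meeting $\mu$ in $2^{\poly(n)}$ points.

For a hyperbolic piece consider representations of the fundamental group of its double in $O(3,1)$. For an $I$-bundle consider representations of the fundamental group of its base in $O(2,1)$. In both cases require peripheral elements to be unipotent. Using the triangulation, this is a real algebraic set defined by $\poly(n)$ equations of bounded degree, with bounded integer coefficients, in $\poly(n)$ unknowns. The holonomies of complete finite-volume structures form an open and closed subset. Every component has a point with coordinates at most $2^{2^{\poly(n)}}$ \cite{BR10}. So there is such a structure in which the curves of $\mu^1$ have length $2^{\poly(n)}$. For a hyperbolic piece it is the unique one.

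In these structures choose Bers decompositions, by simple geodesics of length at most $Cg_0$ \cite{Bus92}, of the geodesic boundaries and of the bases. For a non-orientable base, one-sided geodesics are allowed. Lift those in the bases to $\partial_+Y$ and add the boundaries of the annuli, to get $\mu^2$. By the collar lemma $\mu^2$ meets $\mu^1$ in $2^{\poly(n)}$ points. By (T1), $\poly(n)$ moves lead from $\mu$ to $\mu^2$.

Cut the $I$-bundles into pages, along the frontiers of neighbourhoods of the chosen geodesics. Thicken every JSJ annulus that has no Seifert piece next to it to a solid torus. The pieces meeting $\partial_+Y$ that are neither hyperbolic nor pages are now Seifert fibred. From these keep only collars of the boundary tori that meet $\partial_+Y$; they are the bindings. Discard the pieces missing $\partial_+Y$, and replace each hyperbolic piece $G$ by $G^\circ$. By (G2), the curves of $\mu^2$ on $G^\circ$ still have length at most $Cg_0$. The components of the result are standard, and Lemma \ref{split}(a) applies.

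Finally, changing the gluing along a hinge by a Dehn twist does not change the homeomorphism type of the pair. So Lemma \ref{kernel} gives the size bound.
\end{proof}

An embedding of a standard pair is \emph{degenerate} if some complementary region is a solid torus $W$ of one of the following two types.
\begin{enumerate}[(D1)]
\item $W$ fills a torus cusp of the guts, and its meridian has normalised length at most $L_1$.
\item $W$ fills a binding with $b$ hinges, its meridian has intersection number $p$ with their core, and $pb\le1$.
\end{enumerate}

The next lemma is proved in Section \ref{sec4}. Its bound does not depend on $V_0$.

\begin{lemma}\label{meridian}
For a non-degenerate embedding of a standard pair $(Y,\mu)$, there is an essential simple closed curve $\alpha\subset\partial_+Y$ that meets $\mu$ in at most $2^{\poly(g_0)}$ points, such that $\hat Y$ with a $2$-handle attached along $\alpha$ embeds.
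\end{lemma}

\begin{lemma}\label{increase}
Let $(Y,\mu)$ be standard. Perform $d$ elementary moves and one surgery, and let $Z$ be as in Lemma \ref{realise}. Then $V(Z)\le V(Y)+C(g_0^2+d)$.
\end{lemma}

\begin{proof}
Let $G$ be one of the guts, and let $\ell$ be the total length of $\mu$ on its geodesic boundary. For every $\theta\in[0,\pi]$ there is a convex structure on $G$, with the same cusps, that is bent by the angle $\theta$ along these curves \cite{BO04}. Its volume is concave in $\theta$ \cite{CS06}, and by the Schl\"afli formula its derivative at $0$ is $\ell/2$. At $\theta=\pi$ the curves are cusps and the boundary consists of geodesic thrice-punctured spheres. This structure therefore has volume at most $\vol G+\pi\ell/2$.

Attach the $d$ collars to $Y$ and double. Drill out every curve occurring in the sequence of pants decompositions, at a level within its lifetime, putting the last decomposition on the mirror. Call the result $N$. Incompressible thrice-punctured spheres and tori cut $N$ into two copies of each structure just described, two blocks for each move, products, and Seifert pieces. Each block is made of one or two regular ideal octahedra \cite{Ago03}. Hyperbolic pieces glue isometrically along thrice-punctured spheres, so $\frac12v_3\|N\|\le V(Y)+C(g_0^2+d)$. The double of $Z$ along the surgered surface is a Dehn filling of $N$.
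\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA} assuming Lemma \ref{meridian}.]
Put $g_0=g(M)$. By Lemma \ref{meridian} and (T1), the curve $\alpha$ is reached in $d=\poly(g_0)$ moves. Let $K=\poly(g_0)$ be the resulting bound on the increase in Lemma \ref{increase}. Define
\[
\Phi(Y)=V(Y)+(K+1)g(Y),\qquad V_0=\Phi(M)\le\poly(n).
\]
Start by applying Lemma \ref{reduce}. A \emph{round} takes a reduced pair and applies Lemma \ref{standard}. For each resulting pair $(Y,\mu)$ and each embedding of it, we then form a new pair as follows and apply Lemma \ref{reduce} to it.

In case (D1), attach $W$ to $Y$. The slope is an edge path of length $\poly(V_0)$, so the size stays $\poly(V_0)$. By Lemma \ref{drop}, applied to the double of the guts, $V$ drops by at least $\eta$.

In case (D2), also attach $W$. If $p=0$, the slope is the core of a hinge, and a curve of $\mu$ now bounds a disc. If $p=b=1$, attaching $W$ has the same effect on the pair as de\-le\-ting the binding. Suppose its hinge belongs to a page. Then an essential arc from that hinge to itself, times the interval, is a compressing disc. In both situations $g$ drops when Lemma \ref{reduce} is applied, and $V$ does not increase. Suppose instead that the hinge belongs to the guts. Then in the double we fill a rectangular cusp along one of its sides, and $V$ drops by at least $\eta$. In all these cases $\hat Y$ is unchanged.

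If the embedding is not degenerate, move to a pants decomposition containing $\alpha$, perform surgery on $\alpha$, and pass to $Z$. Since $\hat Y$ with the $2$-handle embeds, $\cost(\hat Y,\mu)\le d+1+f(Z,\mu')$. The size is $\poly(V_0)$ by Lemma \ref{realise}. Here $g$ drops, and $V$ rises by at most $K$.

So every round lowers the total of $\Phi$ by at least $\eta/2$, and the bounds $g_0$ and $V_0$ remain valid. Every pair entering a later round was made from a standard pair by a bounded number of operations. Its size is therefore at most one fixed polynomial in $V_0$, however many rounds came before. Thus a round costs at most $R=\poly(n)$ moves. By induction on $\Phi$, every such pair has $f\le2R\Phi/\eta\le\poly(n)$.
\end{proof}

\section{Proof of Lemma \ref{meridian}}\label{sec4}

We begin with a normal form. Let $X$ be irreducible and $\partial$-irreducible. Let $E$ be a finite union of disjoint properly embedded arcs, none homotopic into $\partial X$. Fix finitely many \emph{walls}: polygons with disjoint interiors, whose sides lie alternately in $E$ and in $\partial X$. An arc in a wall is \emph{normal} if it joins two sides that are distinct and not adjacent. The proof below adapts the disc complex method of Bachman, Derby-Talbot and Sedgwick \cite{BDS12}. The difference is that we let $\partial P$ slide across the ends of $E$.

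\begin{lemma}\label{normal}
Let $P\subset X$ be connected with non-empty essential boundary, and either essential or $\partial$-strongly irreducible. Then $P$ is isotopic to a surface meeting the walls only in normal arcs.
\end{lemma}

\begin{proof}
A \emph{position} is an isotopic copy of $P$ transverse to $E$, and its \emph{weight} is $|P\cap E|$. Positions are \emph{equivalent} if they are isotopic through positions. A \emph{disc} for a position is a compressing or $\partial$-compressing disc for $P-E$ in $X-E$, and its \emph{trace} is its intersection with $P$. The disc $D$ is \emph{honest} if its trace is essential in $P$. Otherwise the trace cuts off a disc $\Delta\subset P$ meeting $E$, and $D\cup\Delta$ cuts off a ball. Replacing $\Delta$ by $D$ then gives a position $P/D$ of smaller weight.

Consider the curves of $P$ in the walls that are not normal arcs. Call such a curve \emph{trivial} if it is a circle, or an arc with both ends on one side in $\partial X$, and it is inessential in $P-E$. Trivial curves can be removed by disc swaps, which only delete other curves. If there is a non-trivial one, take an innermost such. After swaps it cuts off a \emph{wall disc}, with interior disjoint from $P$. A wall disc may be a disc as above. It may also meet $E$ in a segment between two points of $P$ (an \emph{edge disc}), or in a segment from $P$ to $\partial X$ (a \emph{half disc}). In these two cases we identify it with the frontier of its neighbourhood, which is a dishonest disc.

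If $P$ is essential, a position of least weight has no discs, and we are done. Otherwise suppose for a contradiction that every position transverse to the walls has a wall disc. By induction on the weight we define the \emph{sign} of a position, which is one of the two sides of $P$. The sign of an honest disc is its side. The sign of a dishonest disc $D$ is the sign of $P/D$. We show that all discs for a position have the same sign, which is then the sign of the position.

\emph{Disjoint discs $D,D'$ have the same sign.} If both are honest, this is $\partial$-strong irreducibility. If only $D'$ is honest, it survives as an honest disc for $P/D$. If neither is honest, the discs $\Delta$ and $\Delta'$ are disjoint or nested. In the first case $P/D$ and $P/D'$ have a common reduction. In the second, one of them reduces to the other or is equivalent to it.

\emph{Discs on the same side have the same sign.} They are joined by a sequence of discs in which consecutive ones are disjoint, by the usual outermost arc surgery \cite[Section 2]{BDS12}.

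\emph{Wall discs $D,D'$ on opposite sides, whose traces meet only in $E$, have the same sign.} We may assume that the traces share a point, and then they share exactly one. If both are edge discs, $P/D$ and $P/D'$ are equivalent. If $D$ is a half disc and $D'$ is an edge disc, then $D'$ becomes a half disc for $P/D$, which reduces it to $P/D'$.

If both are half discs, they show that an arc $e$ of $E$ is parallel into $P$. Isotope $P$ to contain $e$, and rotate it about $e$ so that near $e$ it meets the walls only in $e$. Both $P$ and $P/D$ are small perturbations of this surface, and $D,D'$ may be taken to lie near $e$. Near $e$ the position $P/D$ meets the walls only in normal arcs parallel to $e$. So a wall disc for $P/D$ lies away from $e$. It is a disc for $P$ disjoint from both $D$ and $D'$.

\emph{All discs have the same sign.} Take a disc on each side. Choose a generic isotopy through positions that starts with the first disc shrunk off the walls and ends with the second shrunk off the walls. At the two ends these discs are disjoint from every wall disc. At a moment of tangency, the patterns just before and just after appear simultaneously on two nearby copies of the walls that share their sides in $E$. The corresponding wall discs have traces meeting only in $E$, so they have the same sign. This completes the induction.

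Now take any compressing or $\partial$-compressing disc for $P$. It can be made disjoint from $E$ by pushing fingers of $P$ along it. Each finger is undone by a dishonest disc, so the sign does not change. Hence the sign of $P$ is the side of this disc. But there are such discs on both sides, a contradiction.
\end{proof}

\textbf{The manifold and its walls.} Take a non-degenerate embedding of a standard pair. Re-embed $\hat Y$ so that its complement is a union $H$ of handlebodies. By Observation \ref{knot}, replace every region at a torus cusp of the guts that is not a solid torus by a solid torus whose meridian has normalised length above $L_1$. This gives $\Sph=X\cup H$, with the same $H$.

From now on, guts and bindings include the regions that fill them in $X$. By (G1) and (G2), applied to their doubles, the guts are hyperbolic with geodesic boundary. They have only annular cusps, and their curves of $\mu$ have length at most $Cg_0$. Since (D2) fails, the hinges are incompressible and no essential disc in a piece meets them in at most one arc. By an outermost arc argument, $X$ is irreducible and $\partial$-irreducible and the hinges are essential.

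Take the Delaunay decomposition of the guts \cite{Koj92}, which is dual to the cut locus of their boundary. In the universal cover, each cell is a truncated polyhedron spanned by finitely many boundary planes. It has a \emph{centre} equidistant from these planes. Subdivide the cells into truncated tetrahedra, and insert flat tetrahedra where two subdivisions of a face disagree. A flat tetrahedron has angles $0$ and $\pi$, and we give it the centre of an adjacent cell.

We name a tetrahedron $ABCD$ after its four planes. The edge $AB$ is the common perpendicular of $A$ and $B$, with dihedral angle $\theta_{AB}$. If $A$ and $B$ are tangent, the edge is \emph{degenerate}: we put $\theta_{AB}=0$, and after truncation it is a square in a hinge. Cut each page into two hexagonal prisms along three vertical squares.

The walls are the hexagonal faces of the tetrahedra, the squares in the pages, and the squares into which the hinges are now divided. Their sides that are not in $\partial X$ make up $E$. Each arc of $E$ doubles to an essential loop in the double of $X$, so it is not homotopic into $\partial X$. The \emph{cells} are the tetrahedra, the prisms and the bindings. We give them the angle $\pi/2$ along $\partial X$. Along an arc of $E$ in a hinge, the binding has angle $\pi$ and the other two cells have angle $\pi/2$. So the angles around every arc of $E$ add up to $2\pi$.

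Put the surface $P$ of (T4) in the position of Lemma \ref{normal}. Following Casson and Lackenby \cite{Lac00}, a component $F$ of its intersection with a cell has \emph{area}
\[
a(F)=\sum(\pi-\text{angle})-2\pi\chi(F),
\]
summed over the points where $\partial F$ crosses edges of the cell. If $P$ has $k$ boundary curves, the areas add up to $-2\pi\chi(P)=2\pi(k-2)$. If $F$ has $m\ge1$ arcs on $\partial X$, each of them has \emph{share} $a(F)/m$.

The angles can be arbitrarily small, so it is not obvious that area controls length. The next two lemmas show that it does. In them, $q$ denotes a quantity $\poly(g_0)$.

\begin{lemma}\label{geometry}
The edges of every tetrahedron have weights $\omega\ge\theta$, equal to $\theta$ on non-degenerate edges, whose sum at each of the four planes is at most $\pi$. For every face $h$ meeting a plane $A$ there is a point $p(h,A)$ on the line of $h$ in $A$, depending only on $h$ and $A$, such that the following hold.
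\begin{enumerate}[(a)]
\item If $h,h'$ are the faces at $AB$, then $d(p(h,A),p(h',A))\le q\min(\omega_{AB},\pi-\theta_{AB})$.
\item $\pi-\theta_{AB}\le q(\pi-\omega_{CD})$.
\item If $AB$ is degenerate, then for every face $h$ of the tetrahedron at $A$, the point $p(h,A)$ is within distance $q$ of the standard neighbourhood of that cusp of $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
The \emph{shadow} of $B$ is its orthogonal projection to $A$. If $AB$ has length $x>0$, it is a disc of radius $\log\coth(x/2)$ about the end of $AB$. If $AB$ is degenerate, it is a horodisc. Shadows of different planes are disjoint, as in \cite{Bas93}. So each embeds in $\partial X$, modulo the parabolic in the degenerate case, with area at most $2\pi g_0$. In particular the radii are at most $\log g_0+O(1)$.

Let $v$ be the projection of the centre to $A$. The centre lies on the bisector of $A$ and $B$, and $\coth(x/4)\le2\coth(x/2)$. Hence $v$ is within $\log2$ of the shadow of $B$; the same holds in the degenerate case, and for $C$ and $D$. Let $\sigma$ be the triangle that the tetrahedron cuts out of $A$. It follows that the lines containing the sides of $\sigma$ pass within $\log g_0+O(1)$ of $v$.

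Suppose $AB$ is degenerate. The opposite side of $\sigma$ stays within a bounded distance of the shadows of $C$ and $D$. So it misses the horodisc at some universal depth inside the shadow of $B$. Let $\omega_{AB}$ be the area of the part of this smaller horodisc in $\sigma$. Reflection in the bisector shows that we get the same number at $B$. The area of $\sigma$ is $\pi$ minus its angle sum, so the weights at $A$ add up to at most $\pi$.

Let $p(h,A)$ be the point of the line nearest to $v$, or equivalently to the centre. The points equidistant from the three planes of $h$ form a line orthogonal to $h$. So $p(h,A)$ does not depend on the tetrahedron. It is within $\log g_0+O(1)$ of $v$, which gives (c).

Use the hyperboloid model of $A$ based at $v$, and let $|\cdot|$ be the Euclidean norm. The outward unit normals $n_h$ of the sides of $\sigma$ have norm at most $q$. If the model were based at the end of a non-degenerate edge $AB$, the vectors $n_h+n_{h'}$ and $n_h-n_{h'}$ would have norms $2\sin(\theta_{AB}/2)$ and $2\cos(\theta_{AB}/2)$. Changing the base point costs a factor $q$, so
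\[
|n_h+n_{h'}|\le q\,\omega_{AB},\qquad|n_h-n_{h'}|\le q(\pi-\theta_{AB}).
\]
For a degenerate edge, $n_h+n_{h'}$ is a null vector. Its norm is $\sqrt2$ times the length of the horocycle through $v$ between the two sides, which is $O(\omega_{AB})$. So both inequalities hold in that case too. The point $p(h,A)$ is a $q$-Lipschitz function of $\pm n_h$, and (a) follows.

Comparing both $n_h$ and $n_{h'}$ with the third normal gives $|n_h-n_{h'}|\le q(\omega_{AC}+\omega_{AD})$. The Lorentzian norm of $n_h-n_{h'}$ is $2\cos(\theta_{AB}/2)$, and it is at most the Euclidean norm. The weight sums at $C$ and $D$ bound $\omega_{AC}$ and $\omega_{AD}$ by $\pi-\omega_{CD}$. This proves (b).
\end{proof}

A normal arc is \emph{vertical} if both its ends lie on $\partial X$. In a tetrahedron it is parallel to an edge, possibly a degenerate one. A \emph{strip} is a disc piece of $P$ bounded by two vertical arcs and two arcs on $\partial X$. In a tetrahedron its two vertical arcs are parallel to the same edge.

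\begin{lemma}\label{areas}
Every piece of $P$ has non-negative area. Let $\beta\subset\partial P$ be an arc of share $s$, on a piece that is not a strip.
\begin{enumerate}[(a)]
\item If $\beta$ lies in a page or a binding, then $s\ge\pi/3$.
\item If $\beta$ lies in a tetrahedron, in the plane $A$, and ends on hexagonal faces $h,h'$, then $d(p(h,A),p(h',A))\le qs$.
\item If $\beta$ lies in a tetrahedron and ends at a vertical arc parallel to $AB$, then $\pi-\theta_{AB}\le qs$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each of the $m$ arcs on $\partial X$ contributes $\pi$ to the sum defining the area. So if the piece is not a disc, or if $m\ge3$, its area is non-negative and its shares are at least $\pi/3$. For such shares all three claims hold, by Lemma \ref{geometry}(a). It remains to treat discs with $m\le2$.

In pages and bindings all walls are squares. So either all wall arcs of the disc are vertical, or none is and $m=0$. In a prism the latter gives area $\pi$, and $m=1$ is impossible by parity. In a binding, $m=0$ or $m=1$ would give (D2). If $m=2$, we have a strip.

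In a tetrahedron, crossing an edge $e$ contributes $\pi-\theta_e\ge\pi-\omega_e$. This includes crossing the square of a degenerate edge from side to side. Two consecutive crossings are at edges sharing a plane, so together they contribute at least $\pi$. If $m=0$, there are either three crossings, at the three edges of one plane, or at least four. Either way the area is non-negative.

Suppose $m=1$, with $\beta\subset A$. By normality, the rest of the boundary has two crossings or at least four. With four or more the area is at least $\pi$. With two, they are at $BC$ and $BD$, say, and $\beta$ cuts off the corner $AB$. The area is at least $\pi-\omega_{BC}-\omega_{BD}\ge\omega_{AB}$, which gives (b).

Suppose $m=2$. The area is the total contribution of the crossings on the two paths joining the two arcs, and there is at least one crossing. If one path has two or more, the area is at least $\pi$. Otherwise some path runs from $A$ across $CD$ to $B$, say, and the area is at least $\pi-\omega_{CD}$. Now (c) follows from Lemma \ref{geometry}(b). The arc in $A$ has one end on the face $ACD$. If its other end is on a different hexagonal face, it cuts off the corner $AC$ or $AD$. These have weight at most $\pi-\omega_{CD}$, which gives (b). The arc in $B$ is symmetric.
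\end{proof}

\begin{proof}[Proof of Lemma \ref{meridian}.]
At least $k-1\ge1$ boundary curves of $P$ are meridians, and the total area is $2\pi(k-2)$. So there is a meridian $\alpha_0$ whose arcs have total share at most $2\pi$. If $\alpha_0$ misses the walls, it is a curve of $\mu$ and we are done.

Call an arc of $\alpha_0$ \emph{thin} if it lies on a strip that is in a page, in a binding, or parallel to a degenerate edge. Call it \emph{heavy} if it is not on a strip, and it lies in a page or a binding or ends at a vertical arc parallel to a degenerate edge. By Lemma \ref{areas}(a) and (c), there are at most $q$ heavy arcs. A thin arc is adjacent only to thin or heavy arcs. So the heavy arcs divide $\alpha_0$ into at most $q$ segments, each either entirely thin or without thin arcs.

\emph{The guts.} A segment without thin arcs lies on the geodesic boundary. In the universal cover, homotope it so that it passes through the points $p(h,A)$ of the faces it crosses. An arc of share $s$ that is not on a strip then has length at most $qs$.

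Consider a maximal run of strips parallel to a non-degenerate edge $AB$. It lies between arcs of shares $s$ and $s'$, in two tetrahedra around $AB$. By Lemma \ref{areas}(c), these tetrahedra have angles at least $\pi-qs$ and $\pi-qs'$ at $AB$. If they are different, the remaining tetrahedra around $AB$ have total angle at most $q(s+s')$. Whether or not they are different, Lemma \ref{geometry}(a) shows that the ends of the run are at distance at most $q(s+s')$.

So each such segment is homotopic to a geodesic segment of length at most $q$. A heavy arc in the guts can be taken to have length at most $q$ outside the standard cusp neighbourhoods, by Lemma \ref{geometry}(a) and (c). The curves of $\mu$ in the guts miss those neighbourhoods and have collars of width $e^{-O(g_0)}$. Hence $\alpha_0$ can be taken to meet them in at most $2^{\poly(g_0)}$ points.

\emph{The thin segments.} A strip in a binding either has inessential boundary, and is parallel into a hinge, or it is a meridian disc. In the second case $pb=2$, and the binding is an $I$-bundle over an annulus or a M\"obius band in which the strip is vertical. Let $B$ be the $I$-bundle formed by these bindings, the pages, and collars on both sides of all hinges. Isotope $P$ so that the strips carrying thin arcs lie in $B$ and are unions of fibres. A thin segment is then one side of a vertical band of $P$.

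Project the part of $\alpha_0$ in $B$ to the base of $B$. Both sides of a band belong to $\partial P$, which is embedded. So the projection of a thin segment crosses nothing, although the two sides of one band have the same projection. After an isotopy, the projections of two heavy arcs cross $O(1)$ times. Indeed, they lie in hexagons, in collars, or in the disc left by cutting the base of a binding along a strip. The projection is therefore a graph with at most $q$ vertices and edges.

Remove small discs about the vertices. We now use the untangling theorem of \cite{MSTW16}: for two systems, each of at most $r$ disjoint curves and arcs on a compact surface, some homeomorphism fixing the boundary makes them cross at most $O(r^4)$ times. So a homeomorphism of the base makes our graph cross the projection of $\mu$ at most $q$ times. Lift it to $B$ and extend by the identity, to get a homeomorphism $\varphi$. A heavy arc in a binding outside $B$ crosses $\mu$ at most once. Altogether $\alpha=\varphi(\alpha_0)$ meets $\mu$ in at most $2^{\poly(g_0)}$ points.

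Finally, $B$ misses the regions that we replaced in forming $X$. So $\varphi$ is also a homeomorphism of $\hat Y$. Since $\alpha_0$ bounds a disc in $H$, the manifold $\hat Y$ with a $2$-handle along $\alpha_0$ embeds. By applying $\varphi$, so does $\hat Y$ with a $2$-handle along $\alpha$.
\end{proof}

\section{Proof of Theorem \ref{thmB}}\label{sec5}

We again lower the volume step by step, but now we keep track of slopes. A \emph{block} is one of the following, with a basis on each boundary torus:
\begin{itemize}
\item a solid torus, $T^2\times I$, or a pair of pants times $\mathbb S^1$, with the standard bases;
\item a finite-volume hyperbolic manifold with a marked triangulation;
\item a \emph{blank}, that is, a solid torus whose meridian is still to be chosen.
\end{itemize}
A \emph{diagram} is a forest of blocks whose tori are glued in pairs by given matrices. A \emph{solution} chooses the meridians of the blanks so that every component is $\Sph$.

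\begin{lemma}\label{blocks}
Let $M$ embed and have a marked triangulation of size $n$. Then $M$, with its bases, is a connected sum of manifolds glued along trees from $\poly(n)$ blocks, none of them blank. The matrices have height $2^{\poly(n)}$. The hyperbolic blocks have size $\poly(n)$ and total volume $V(M)$.
\end{lemma}

\begin{proof}
Use (T3), and cut along the JSJ tori using (T2) and Lemma \ref{cut}. Choose bases by short edge paths. On the two copies of a torus they have intersection numbers $2^{\poly(n)}$, which bounds the matrices. It remains to treat a Seifert piece $S$. Linear algebra over $H_1(S)$ produces only integers of size $2^{\poly(n)}$, and this settles solid tori and $T^2\times I$.

Since $\Sph$ contains no Klein bottle and no non-separating torus, the base of $S$ is planar and its essential annuli are vertical. Some essential annulus is a vertex surface \cite[Section 6]{JT95}. So the fibre has height $2^{\poly(n)}$ on one boundary torus. If there are several boundary tori, each injects in rational homology, so the same holds on all of them.

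The product of the multiplicities $p_i$ of the exceptional fibres is the order of the torsion of $H_1(S)/\langle\text{fibre}\rangle$, so it is $2^{\poly(n)}$. Choose a section that makes the exceptional meridians $(p_i,q_i)$ with $0<q_i<p_i$, and that has height $2^{\poly(n)}$ on all boundary tori but one. In $H_1(S;\mathbb Q)$ the fibre is non-zero, and the boundary curves of the section add up to $\pm\sum q_i/p_i$ times the fibre. This bounds the last height. Now cut the base into pants.
\end{proof}

\begin{lemma}\label{heights}
In a hyperbolic block $N$ of size $m$, the basis curves on $\partial N[\emptyset]$ and the meridians of the $\varepsilon$-tubes have length at most $2^{\poly(m)}$.
\end{lemma}

\begin{proof}
On each cusp let $a,b$ be the basis, with $b$ the longer. Then $b$ has normalised length at least $1$, and $a+Jb$ is at least $J-1$ times as long as $b$. For a suitable $J=O(\sqrt m)$, filling all these slopes gives a closed hyperbolic manifold $N'$, and (G2) applies to the cores. Its fundamental group has a presentation of length $\poly(m)$.

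By a theorem of Agol and Liu \cite{AL12}, improving one of White, the diameter of a closed hyperbolic $3$-manifold is at most a constant times the length of any presentation. So the tubes of $N'$ have radius $\poly(m)$ and meridians of length $2^{\poly(m)}$. By (G2) this bounds the lengths of $a+Jb$, and hence of $a$ and $b$. It also bounds the radii of the tubes of $N$.
\end{proof}

\begin{lemma}\label{graph}
Suppose a diagram has $r$ blocks, none hyperbolic, and matrices of height at most $2^r$. If it has a solution, then it has one of height $2^{\poly(r)}$.
\end{lemma}

\begin{proof}
We use plumbing calculus \cite{Neu81}. By Euclid's algorithm the diagram is a plumbing forest with $\poly(r)$ vertices and integer weights of size $2^{\poly(r)}$. The blanks are leaves with unknown coefficients in $\mathbb Q\cup\{\infty\}$. We also allow \emph{open} vertices, whose integer weight is unknown; the other non-blank vertices are \emph{fixed}. Take a solution, and repeatedly apply the first available move in this list.
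\begin{enumerate}
\item Delete a component consisting of blanks.
\item A blank with coefficient $x$, next to a vertex of degree at most two and weight $w$, merges with it into a blank with coefficient $w-1/x$.
\item Delete a blank with coefficient $1/k$, where $k\in\mathbb Z$. Subtract $k$ from its neighbour and declare that neighbour open.
\item Delete a leaf with coefficient $0$ together with its neighbour.
\item Blow down a vertex of weight $\pm1$ and degree at most two.
\item Delete a vertex of weight $0$ and degree two, and merge its neighbours, adding their weights. The result is open if either of them was.
\end{enumerate}
Suppose no move applies to some component. Then its vertices of degree at most two have $|w|\ge2$, since an isolated $0$ would give $\mathbb S^2\times\mathbb S^1$. Its blanks are exceptional fibres at vertices of degree at least three. If it has no such vertex, it is a lens space with non-trivial homology. If it has one, it is Seifert fibred with at least three exceptional fibres. If it has more, it contains an incompressible torus. None of these is $\Sph$, so the process ends with the empty forest.

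Let $w_0$ be the sum of the absolute values of the fixed weights, plus twice the number of vertices. No move increases $w_0$. Now undo the moves, choosing the unknowns afresh. An unknown that was required to be $0$ or $\pm1$ gets that value. An unconstrained weight gets $0$, and an unconstrained blank gets $\infty$. Any other unknown is determined by the formula for the move. Each step raises the largest open weight by at most $w_0$. A blank created in undoing move 3 has height at most that weight plus $w_0$, and undoing move 2 multiplies a height by at most $w_0+1$. There are $\poly(r)$ steps, and the bound follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}.]
Put $V_0=v_3n$. Apply Lemma \ref{blocks} and attach a blank to each boundary torus of $M$. This diagram has a solution by Fox's theorem. We remove its hyperbolic blocks, in such a way that this solution persists and every solution of the new diagram solves the old one.

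Let $N$ be a hyperbolic block. Replace it by $N^\circ$ from Lemma \ref{kernel}, together with solid tori for the tubes. By Lemma \ref{heights} and (G2), the new matrices have height $2^{\poly(n)}$. In our solution, some region $W$ of $\Sph-N^\circ$ is a solid torus whose meridian $s$ has normalised length at most $L_1$. Otherwise Observation \ref{knot} and (G1) would make $\Sph$ hyperbolic.

Cut the diagram at $\partial W$. To the side of $W$ glue a trefoil exterior, made of three blocks, with its meridian along $s$. This side is $\Sph$ exactly when $W$ is a solid torus with meridian $s$, since only the meridional filling of the trefoil exterior gives $\Sph$. On the other side use $N^\circ(s)$. It embeds and has a marked triangulation of size $\poly(V_0)$. Decompose it by Lemma \ref{blocks}, putting different summands in different components.

By Lemmas \ref{drop} and \ref{kernel}, the total volume drops by at least $\eta$. So there are $\poly(n)$ steps. Each adds $\poly(n)$ blocks and matrices of height $2^{\poly(n)}$, with polynomials that do not depend on the number of earlier steps. Lemma \ref{graph} finishes the proof.
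\end{proof}

\section{Proof of Lemma \ref{lemC}}\label{sec6}

A filling from Theorem \ref{thmB} may need exponentially many tetrahedra, so we cannot just hand it to Sphere Recognition. We crush it instead.

Every manifold that embeds satisfies the condition
\begin{equation}\tag{H}
H_1(\partial M;\mathbb Z)\to H_1(M;\mathbb Z)\ \text{ is onto.}
\end{equation}
Condition (H) is inherited under the operations in (T3). It excludes summands $\mathbb{RP}^3$, $L(3,1)$ and $\mathbb S^2\times\mathbb S^1$, as well as $1$-handles joining different boundary components of a connected manifold. So, under (H), a manifold embeds if and only if all components left by crushing do. Crushing creates no new boundary tori.

\textbf{The certificate.} The certificate is a sequence of steps of the two kinds below, applied to the components at hand. Normal coordinates are written in binary, and connectedness is checked with the algorithm of \cite{AHT06}. When a component has no boundary torus left, we cap its spheres and use the certificate of \cite{Iva08,Sch11} for $\Sph$.

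\emph{Step 1.} Check (H), and crush a given normal sphere or disc that contains a quadrilateral.

\emph{Step 2.} If desired, first replace one tetrahedron by three with the same boundary, by the $0$--$2$ move that turns an octagon into four triangles and a quadrilateral. We are then given a connected normal surface $F$ and a non-empty set $I$ of one-vertex boundary tori. On each of these $\partial F$ must contain essential curves, and $\chi(F)$ plus the number of these curves must be positive. Let $N$ be the filling of the tori in $I$ along these slopes, and check (H) for $N$. Then $F$ caps off to a sphere or disc $\hat F\subset N$. Crush it.

We explain how to compute this last crushing. The slope meets the three edges of a torus in $a$, $b$ and $a+b$ points, with $a\le b$. If $a=0$, layer one tetrahedron on the torus to make these numbers $1,1,2$. Now $N$ is triangulated by layering repeatedly on the heaviest edge until the numbers are $1,1,2$, and then folding the torus along the heaviest edge. The surface $\hat F$ is normal in this triangulation.

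A layer with $a<b$ contains quadrilaterals of $\hat F$ that miss the pair of opposite edges glued to the lightest edge. Crushing it identifies its two outer triangles with its two inner ones, taking heaviest edge to heaviest edge. So we get the same result by folding the torus along its heaviest edge at once, and crushing the tetrahedra that contain quadrilaterals of $F$. This takes polynomial time.

Step 2 adds at most $|I|+2$ tetrahedra and removes at least $|I|$ tori. So both steps lower the number of tetrahedra plus four times the number of tori, and there are linearly many steps. If the output of a step embeds, then so does its input.

\textbf{Existence of the certificate.} Let $M$ have $t$ tetrahedra and a boundary torus, and suppose that it embeds. We find a step of polynomial size whose output embeds. We use the fact that every non-negative integer solution of a homogeneous integer linear system is a sum of fundamental solutions of polynomial bit size (see \cite{HLP99}). Fundamental surfaces are connected. Also, a vertex link that is a summand of a surface is a component of it.

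If some normal disc is not a vertex link, one of its fundamental summands has $\chi>0$, and Step 1 applies. Otherwise $M$ is irreducible and $\partial$-irreducible, has no normal spheres, and has exactly one vertex on each boundary component \cite[Proposition 5.15]{JR03}. Take the filling of Theorem \ref{thmB} and the surface $P$ of (T4). Let $I_0$ be the set of tori carrying no non-meridian of $\partial P$. For a surface $F$ whose essential boundary curves on $I_0$ are meridians, let $\psi(F)$ be $\chi(F)$ plus the number of these curves.

If $P$ is essential, we may take it to be normal, and $\psi(P)\ge1$. Otherwise $\psi(P)=2$ and $\chi(P)<0$, and we may take $P$ to be almost normal \cite[Theorem 1.1]{BDS12}. Its exceptional piece is an octagon, or two normal discs joined by a tube or by a half-tube along $\partial M$. Removing a tube or half-tube leaves a normal component with $\psi>0$ that is not a vertex link. So we may assume that either $P$ is normal with $\psi(P)>0$, or it has one octagon and $\psi(P)=2$.

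Add to the matching equations the condition that on each torus of $I_0$ the boundary is a combination of the meridian and the trivial curve. These equations have coefficients $2^{\poly(t)}$, and $\psi$ is linear on their solutions. Write $P$ as a sum of fundamental solutions.

Suppose a normal summand has $\psi>0$. It has an essential curve on $I_0$, since otherwise it would be a sphere, a projective plane, or a disc that is not a vertex link. If there is no such summand, then the summand with the octagon has $\psi\ge2$. It too has an essential curve on $I_0$, since otherwise it would be a sphere with one octagon. As there are no normal spheres, such a sphere would bound a ball on both sides \cite{Tho94,Sch11}, although $\partial M\ne\emptyset$.

In both cases this summand serves as $F$ in Step 2. The manifold $N$ lies in $\Sph$, so the output embeds. This proves Lemma \ref{lemC}, and with it Theorem \ref{main}. \qed

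\section{Conclusion}\label{sec7}

We have shown that embeddability in $3$-space is NP-complete. We made no attempt to keep the degrees of the polynomials small. The sphere entered the proof through the theorems of Fox and Li and through Observation \ref{knot}, which suggests the first question below. The second asks whether first homology is the only source of hardness.

\begin{question}
Fix a closed $3$-manifold $N$. Is embeddability of $2$-complexes in $N$ in NP?
\end{question}

\begin{question}
Is embeddability of a $2$-complex in $3$-space fixed-parameter tractable in its first Betti number?
\end{question}

\end{document}
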